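# Sharp-interface large deviations for the stochastic Allen–Cahn equation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertini, Buttà and Pisante proved a large deviations upper bound for the stochastic Allen–Cahn approximation of mean curvature flow in dimensions 2 and 3. We prove it in every dimension $d\ge2$ and for stronger noise. When the correlation length of the noise is small compared with the interface width, we also prove a lower bound. It matches the upper bound at all smooth evolutions and gives a full large deviation principle along subsequences. The main step is to extend the Röger–Schätzle theorem on the diffuse Willmore functional to all dimensions.

## 1. Setting and results

### 1.1 The model

Let $d\ge2$ and $Q=[0,T]\times\mathbb T^d$. The norms of $L^2(\mathbb T^d)$ and $L^2(Q)$ are $\|\cdot\|$ and $\|\cdot\|_Q$. The parameter $\varepsilon\le 1/2$ runs through an arbitrary sequence tending to $0$. Consider
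$$du=\big(\Delta u-\varepsilon^{-2}W'(u)\big)dt+\sqrt{2\lambda_\varepsilon}\;j_\varepsilon*dB_t,\qquad u_0=\bar u^\varepsilon. \tag{1}$$
Here $B$ is a cylindrical Wiener process on $L^2$, $\lambda_\varepsilon>0$, and $j_\varepsilon\in L^2$ satisfies $|\hat j_\varepsilon|\le\hat j_\varepsilon(0)=1$. The solution $u^\varepsilon$ is constructed in §4.

The potential $W\in C^2(\mathbb R;[0,\infty))$ vanishes exactly at $\pm1$, and
$$W''(\pm1)>0,\qquad \liminf_{|s|\to\infty}W''(s)>0,\qquad |W''|\le C(1+\sqrt W).$$
Put $G(s)=\int_0^s\sqrt{2W}$ and $\tau=G(1)-G(-1)$. To a function $u$ we attach
$$e=\tfrac\varepsilon2|\nabla u|^2+\tfrac1\varepsilon W(u),\qquad \xi=\tfrac\varepsilon2|\nabla u|^2-\tfrac1\varepsilon W(u),\qquad w=-\varepsilon\Delta u+\tfrac1\varepsilon W'(u).$$
We write $F_\varepsilon(u)=\int e$, $\mathcal W_\varepsilon(u)=\varepsilon^{-1}\int w^2$ and $\mu^u_\varepsilon=e\,dx$. The associated $(d-1)$-varifold is $V^u_\varepsilon=\mu^u_\varepsilon\otimes\delta_{(\nabla u)^\perp}$, with a fixed plane used where $\nabla u=0$.

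The initial data $\bar u^\varepsilon\in H^1$ are deterministic and satisfy $\sup_\varepsilon F_\varepsilon(\bar u^\varepsilon)<\infty$, $\bar u^\varepsilon\to\bar u$ in $L^1$, and $\mu_\varepsilon^{\bar u^\varepsilon}\to\bar\mu$. These hypotheses cover the setting of [BBP].

As in [BBP], the state space is $\mathcal X=C([0,T];L^1)\times\mathbf V$. Here $\mathbf V$ is the set of varifold-valued paths of essentially bounded mass, with the bounded weak* topology. We study the laws of $\pi_\varepsilon(u^\varepsilon)$, where $\pi_\varepsilon(u)=(u,(V_\varepsilon^{u_t})_t)$. Fix a continuous separable metric $\mathsf d$ on $\mathcal X$ that induces the topology on sets of bounded mass.

### 1.2 Rate functions

Let $V\in\mathbf V$, $\mu_t=|V_t|$ and $d\mu=d\mu_t\,dt$. Following [MR], $\tau^{-1}V$ is an *$L^2$-flow* if:

- $\tau^{-1}V_t$ is an integral varifold for a.e. $t$, with mean curvature $H\in L^2(\mu)$;
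- there is a *velocity*, that is, a normal field $\nu\in L^2(\mu)$ with $|\int(\partial_t\psi+\nu\cdot\nabla\psi)\,d\mu|\le C\|\psi\|_\infty$ for all $\psi\in C^1_c((0,T)\times\mathbb T^d)$.

The rate function of [BBP] is
$$I(u,V)=\inf_\nu\sup_\psi\Big\{\frac14\int|\nu-H|^2d\mu-\bar\mu(\psi_0)+\int(\psi\,\nu\cdot H-\partial_t\psi-\nu\cdot\nabla\psi)\,d\mu\Big\}, \tag{2}$$
where $\nu$ ranges over velocities and $\psi$ over $C^1_c([0,T)\times\mathbb T^d;[0,1])$. One sets $I=\infty$ unless $\tau^{-1}V$ is an $L^2$-flow and $(u,V)$ is *admissible*.

Admissibility [BBP, Definition 2.6] means that $(u,V)$ is a subsequential limit of $\pi_\varepsilon(v^\varepsilon)$, for paths starting at $\bar u^\varepsilon$ that obey three uniform bounds:

- a bound on $\sup_tF_\varepsilon+\int_0^T\mathcal W_\varepsilon\,dt$;
- a Hölder bound, of exponent below $1/(4d)$, on $t\mapsto v^\varepsilon_t\in L^1$;
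- a Hölder bound, of exponent below $1/2$, on the $L^1$ modulus of continuity of $t\mapsto\mu_\varepsilon^{v_t^\varepsilon}(\phi)$, for test functions $\phi\in C^1$.

Let $\mathcal E=H^1(0,T;L^2)\cap L^2(0,T;H^2)$ and $\mathcal P_\varepsilon=\{v\in\mathcal E: v_0=\bar u^\varepsilon,\ W'(v)\in L^2(Q)\}$. The Allen–Cahn action of $v\in\mathcal P_\varepsilon$ is
$$S_\varepsilon(v)=\tfrac\varepsilon4\|\partial_tv-\Delta v+\varepsilon^{-2}W'(v)\|_Q^2 .$$
Its lower $\Gamma$-limit is
$$\underline S(z)=\sup_{\delta>0}\,\liminf_{\varepsilon\to0}\,\inf\{S_\varepsilon(v):v\in\mathcal P_\varepsilon,\ \mathsf d(\pi_\varepsilon v,z)<\delta\}.$$
The upper $\Gamma$-limit $\overline S$ is defined in the same way with $\limsup$.

### 1.3 Previous results

The best result I know for the joint limit in (1) is the main theorem of [BBP]. It gives the upper bound with speed $\varepsilon\lambda_\varepsilon$ and rate $I$, provided that $d\le3$ and
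$$\varepsilon\lambda_\varepsilon\|\nabla j_\varepsilon\|^2+\varepsilon^{-1}\lambda_\varepsilon\|j_\varepsilon\|^2\to0. \tag{3}$$
No lower bound is proved there.

On the deterministic side, the limiting action was proposed by Kohn, Otto, Reznikoff and Vanden-Eijnden [KORV]. Mugnai and Röger [MR] proved a $\Gamma$-liminf inequality for $d\le3$.

Both [MR] and [BBP] rest on the theorem of Röger and Schätzle [RS], which settled the modified De Giorgi conjecture for $d=2,3$. In general dimension, Nguyen and Wang [NW] obtained equipartition and integrality under an $L^q$ bound on the diffuse mean curvature with $q>d-1$. The action controls only $q=2$.

### 1.4 New results

**Theorem 1.** *Let $d\ge2$ be arbitrary, and assume*
$$\rho_\varepsilon:=\lambda_\varepsilon\sum_{k\in\mathbb Z^d}|\hat j_\varepsilon(k)|^2\log(\varepsilon^{-1}+|k|)\to0. \tag{4}$$

**(a)** *The function $\underline S$ has compact sublevel sets, $\underline S\ge I$, and for every closed $\mathcal C\subset\mathcal X$,*
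$$\limsup_{\varepsilon\to0}\varepsilon\lambda_\varepsilon\log\mathbb P(\pi_\varepsilon u^\varepsilon\in\mathcal C)\le-\inf_{\mathcal C}\underline S\le-\inf_{\mathcal C}I .$$

**(b)** *Assume also that $|1-\hat j_\varepsilon(k)|\le2\pi\gamma_\varepsilon|k|$ for all $k$, with $\gamma_\varepsilon=o(\varepsilon)$. Then for every open $\mathcal O\subset\mathcal X$,*
$$\liminf_{\varepsilon\to0}\varepsilon\lambda_\varepsilon\log\mathbb P(\pi_\varepsilon u^\varepsilon\in\mathcal O)\ge-\inf_{\mathcal O}\overline S .$$
*Every sequence $\varepsilon\to0$ has a subsequence along which the full large deviation principle holds. Its good rate function is the $\Gamma$-limit of $S_\varepsilon$ along that subsequence.*

**(c)** *Let $\Sigma_t=\partial E_t$, $t\in[0,T]$, be a smooth isotopy of closed embedded hypersurfaces, with normal velocity $\nu$ and mean curvature vector $H_\Sigma$. Let $z=(\chi,V)$, where $\chi_t=2\cdot\mathbf 1_{E_t}-1$ and $V_t$ is $\tau$ times the varifold of $\Sigma_t$. If $\bar u=\chi_0$ and $\bar\mu=|V_0|$, then*
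$$\overline S(z)=\underline S(z)=I(z)=\frac\tau4\int_0^T\!\!\int_{\Sigma_t}|\nu-H_\Sigma|^2\,d\mathcal H^{d-1}dt .$$

Condition (3) implies (4), because $\log(\varepsilon^{-1}+|k|)\le2(\varepsilon^{-1}+\varepsilon|k|^2)$. For a standard mollifier at scale $\varepsilon^\beta$, the comparison is as follows.

| | [BBP] | Theorem 1 |
|---|---|---|
| Dimension | $2,3$ | every $d\ge2$ |
| Noise strength $\lambda_\varepsilon$ | $o(\varepsilon^{\beta d+\max(1,\,2\beta-1)})$ | $o(\varepsilon^{\beta d}/\log\varepsilon^{-1})$ |
| Lower bound | none | for $\beta>1$ |

I do not prove that $\overline S=I$ at nonsmooth paths, and I do not claim that (4) is optimal.

The restriction on the dimension is removed by the following theorem, which for $d\le3$ is due to [RS].

**Theorem 2.** *Let $\Omega\subset\mathbb R^d$ be open, $d\ge2$. Let $u_\varepsilon\in C^2(\Omega)$ satisfy $\sup_\varepsilon\int_\Omega(e+\varepsilon^{-1}w^2)<\infty$ and $\mu_\varepsilon:=e\,dx\to\mu$. Then:*

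1. *$\xi\to0$ in $L^1_{\rm loc}(\Omega)$.*
2. *$\tau^{-1}\mu$ is integer $(d-1)$-rectifiable, and $V_\varepsilon^{u_\varepsilon}$ converges to the rectifiable varifold $V$ with $|V|=\mu$.*
3. *$V$ has mean curvature $H$ with $\int|H|^2d\mu\le\liminf\varepsilon^{-1}\int w^2$.*

*The same holds on $\mathbb T^d$ for $u_\varepsilon\in H^2$ with $W'(u_\varepsilon)\in L^2$.*

The key new estimate is Lemma 3, an integral version of Modica's gradient bound [Mo] that needs no pointwise control of $u$. The probabilistic argument also differs from that of [BBP]. We subtract a nonlinear corrector from the solution, path by path, and then apply Gaussian isoperimetry.

### 1.5 Elementary facts

Write $[s]=\big||s|-1\big|$. There are $L,m>0$ and $r_*\in(0,1/4)$ such that $W''\ge-L$ everywhere and $W''(s)\ge m$ when $[s]\le2r_*$. The hypotheses also give
$$[s]^2\le CW(s),\quad |s-s'|^2\le C|G(s)-G(s')|,\quad \operatorname{dist}(G(s),\{G(\pm1)\})\le CW(s), \tag{5}$$
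$$|W(s)-W(s')|\le\big(|W'(s)|+|W'(s')|+L|s-s'|\big)|s-s'|. \tag{6}$$
Integrating $|(W'^2)'|\le C|W'|(1+\sqrt W)$ for large $|s|$ gives $|W'|\le C(1+W)$. Hence, for $|y|\le R$,
$$|W(s+y)-W(s)|\le C_R|y|(1+W(s)),\qquad |W''(s+y)|\le C_R\big(1+\sqrt{W(s)}\big). \tag{7}$$
Finally, $\varepsilon|\nabla u|^2=e+\xi$, so
$$V^u_\varepsilon(f)=\int\varepsilon|\nabla u|^2f(x,(\nabla u)^\perp)\,dx-\int\xi\, f(x,(\nabla u)^\perp)\,dx. \tag{8}$$
For smooth $f$, the map $P\mapsto|P|^2f(x,P^\perp)$ has gradient bounded by $C|P|$.

## 2. Proof of Theorem 2

We may assume that $u=u_\varepsilon$ is smooth. Indeed, by (8) it suffices to approximate $u$, locally and at fixed $\varepsilon$, so that $\nabla u$ and $w$ converge in $L^2$ and $W(u)$ converges in $L^1$. For $u\in C^2$, mollify.

On the torus, approximate $f=\varepsilon w+(L+1)u$ in $L^2$ by smooth $f_k$, and solve
$$-\varepsilon^2\Delta u_k+W'(u_k)+(L+1)u_k=f_k .$$
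Each $u_k$ is bounded by the maximum principle, hence $C^2$. Monotonicity gives $u_k\to u$ in $H^1$, with $W'(u_k)$ bounded in $L^2$. The equation and (6) then give the required convergence.

Below, $\zeta\in C_c^\infty(\Omega;[0,1])$ and $U\Subset\Omega$ is open. Constants may depend on these, but not on $\varepsilon$. The stress tensor $\mathsf T=e\,\mathrm{Id}-\varepsilon\nabla u\otimes\nabla u$ satisfies
$$\operatorname{div}\mathsf T=w\nabla u,\qquad\operatorname{tr}\mathsf T=(d-1)e-\xi. \tag{9}$$
By Cauchy–Schwarz, $\int|w||\nabla u|\le C$.

### 2.1 The positive part of the discrepancy

**Lemma 3.** $\int\zeta^2\xi_+\le C\varepsilon^{1/3}$.

*Proof.* On $\{\nabla u\ne0\}$, which contains $\{\xi>0\}$, set $n=\nabla u/|\nabla u|$ and
$$A=(n\cdot\nabla)n-(\operatorname{div}n)\,n=\frac{D^2u\,n-\Delta u\,n}{|\nabla u|}.$$
Then $A\cdot n=-\operatorname{div}n$ and $\operatorname{div}A=\operatorname{tr}((Dn)^2)-(\operatorname{div}n)^2$. With $\Pi=\mathrm{Id}-n\otimes n$ we have $Dn=\Pi D^2u/|\nabla u|$. Therefore $\operatorname{tr}((Dn)^2)=|\Pi D^2u\,\Pi|^2/|\nabla u|^2\ge0$. Differentiating $\xi$ as well, we obtain
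$$\operatorname{div}A\ge-|A|^2,\qquad\nabla\xi=\varepsilon|\nabla u|^2A-w\nabla u. \tag{10}$$

For $s>0$, the function $\varphi=\zeta^2(\xi-s)_+$ is Lipschitz and has compact support in $\{\nabla u\neq0\}$. Put
$$J^2=\int_{\{\xi>s\}}\zeta^2\varepsilon|\nabla u|^2|A|^2<\infty .$$
Since $\xi\le\frac\varepsilon2|\nabla u|^2$, the inequality in (10) gives
$$\int\nabla\varphi\cdot A\le\int\varphi|A|^2\le\tfrac12J^2 .$$
The identity in (10) and Cauchy–Schwarz give
$$\int\nabla\varphi\cdot A\ge J^2-\int_{\{\xi>s\}}\big(\zeta^2|w||\nabla u||A|+\zeta|\nabla\zeta|\,\varepsilon|\nabla u|^2|A|\big)\ge J^2-CJ .$$
Thus $J\le C$, uniformly in $s$ and $\varepsilon$. Using (10) and Cauchy–Schwarz again,
$$\int(|\nabla\varphi|+\varphi|A|)\le C .$$

Let $b(0)=0$ and $b'(y)=(1+|y|)^{-d/(d-1)}$, so that $b$ is bounded. From $\int\operatorname{div}(\varphi\, b(u)\,n)=0$ and $|\operatorname{div}n|\le|A|$ we get $\int\varphi\,b'(u)|\nabla u|\le C$. Let $s\downarrow0$ and use $\xi_+^{1/2}\le\sqrt\varepsilon|\nabla u|$. This yields
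$$\int\zeta^2\xi_+^{3/2}b'(u)\le C\sqrt\varepsilon .$$

Since $|\nabla G(u)|\le e$, the function $G(u)$ is bounded in $W^{1,1}_{\rm loc}\subset L^{d/(d-1)}_{\rm loc}$. By (5), $u^2\le C|G(u)|$, so $\int\zeta^2b'(u)^{-2}\le C$. Hölder's inequality now gives
$$\int\zeta^2\xi_+\le\Big(\int\zeta^2\xi_+^{3/2}b'(u)\Big)^{2/3}\Big(\int\zeta^2b'(u)^{-2}\Big)^{1/3}\le C\varepsilon^{1/3}.\qquad\square$$

### 2.2 Density at scale $\varepsilon$

**Lemma 4.** *We have*
$$\int_U\big(\varepsilon^3|D^2u|^2+\varepsilon^{-1}W'(u)^2+\varepsilon|\nabla e|\big)\le C, \tag{11}$$
$$\lim_{\eta\downarrow0}\limsup_{\varepsilon\to0}\mu_\varepsilon\{x\in U:\mu_\varepsilon(B_\varepsilon(x))<\eta\varepsilon^{d-1}\}=0. \tag{12}$$

*Proof.* Expand $\varepsilon w^2=\varepsilon^3(\Delta u)^2+\varepsilon^{-1}W'(u)^2-2\varepsilon W'(u)\Delta u$. Integration by parts and $W''\ge-L$ give
$$-2\varepsilon\int\zeta^2W'(u)\Delta u\ge-C-\frac1{2\varepsilon}\int\zeta^2W'(u)^2 .$$
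Together with the interior $H^2$ estimate, this bounds the first two terms in (11). The third is then bounded by Cauchy–Schwarz.

Next let $\delta\le r_*$. Let $\beta$ be the continuous function that equals $s\mp1$ for $|s\mp1|\le\delta$, vanishes for $[s]\ge2r_*$, and is affine on the remaining intervals. Everywhere $\beta'\ge-\delta/r_*$ and $\beta W'\ge0$. For $[s]<\delta$ we have $\beta'=1$ and, by convexity, $\beta W'\ge W$. Multiplying $w$ by $\zeta^2\beta(u)$ and integrating gives
$$\int\zeta^2\big(\varepsilon\beta'(u)|\nabla u|^2+\varepsilon^{-1}\beta(u)W'(u)\big)\le C\sqrt\varepsilon .$$
Hence $\mu_\varepsilon(U\cap\{[u]<\delta\})\le C(\delta+\sqrt\varepsilon)$.

Now take a grid of cubes of diameter $\varepsilon/2$. A cube $q$ that meets the set in (12) has $\mu_\varepsilon(q)<\eta\varepsilon^{d-1}$. By (5), $|q\cap\{[u]\ge\delta\}|\le C\eta\delta^{-2}\varepsilon^d$. The Hölder and Sobolev inequalities give
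$$\int_{q\cap\{[u]\ge\delta\}}e\le C(\eta\delta^{-2})^{1/d}\,\varepsilon\|e\|_{L^{d/(d-1)}(q)}\le C(\eta\delta^{-2})^{1/d}\int_q(\varepsilon|\nabla e|+e).$$
Sum over these cubes and use (11) on a slightly larger set. The limsup in (12) is then at most $C\delta+C(\eta\delta^{-2})^{1/d}$. Let $\eta\downarrow0$, and then $\delta\downarrow0$. $\square$

### 2.3 Equipartition and rectifiability

As in [Il, HT, RS], we use the discrepancy term in a monotonicity formula. Following Allard's treatment of varifolds, we use it only at good points.

Pass to a subsequence with $V_\varepsilon^{u_\varepsilon}\to V$ and $|\xi|\,dx\to\sigma\le\mu$. Fix $0<r_0<\frac12\operatorname{dist}(U,\partial\Omega)$. By Lemma 3, the measures
$$\omega_\varepsilon=(|w||\nabla u|+\varepsilon^{-1/3}\xi_+)\,dx$$
are locally bounded, uniformly in $\varepsilon$. For $\Lambda\ge1$, let $\mathcal A_\varepsilon^\Lambda$ be the set of $x\in U$ such that
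$$\mu_\varepsilon(B_\varepsilon(x))\ge\Lambda^{-1}\varepsilon^{d-1},\qquad\omega_\varepsilon(B_r(x))\le\Lambda\mu_\varepsilon(B_r(x))\quad\text{for all }r\le r_0 .$$
By Besicovitch's covering theorem, the second condition fails on a set of $\mu_\varepsilon$-measure at most $C/\Lambda$. Together with (12), this gives
$$\lim_{\Lambda\to\infty}\limsup_{\varepsilon\to0}\mu_\varepsilon(U\setminus\mathcal A^\Lambda_\varepsilon)=0. \tag{13}$$

Let $x\in\mathcal A_\varepsilon^\Lambda$ and $E(r)=\mu_\varepsilon(B_r(x))$. The divergence theorem for $y\mapsto\mathsf T(y)(y-x)$, together with (9), gives
$$rE'(r)\ge(d-1)E(r)+\int_{B_r(x)}\big(|\xi|-2\xi_+-r|w||\nabla u|\big).$$
So for $\varepsilon\le r\le r_0$,
$$\frac d{dr}\log\frac{E(r)}{r^{d-1}}\ge\frac{\int_{B_r(x)}|\xi|}{rE(r)}-\frac{2\Lambda\varepsilon^{1/3}}r-\Lambda .$$
Integrate from $\varepsilon$. Since $\varepsilon^{1/3}\log\varepsilon^{-1}$ and $E(r_0)$ are bounded, we obtain
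$$E(r)\ge c_\Lambda r^{d-1}\quad(\varepsilon\le r\le r_0),\qquad\int_\varepsilon^{r_0}\frac{\int_{B_r(x)}|\xi|}{E(r)}\,\frac{dr}r\le C_\Lambda. \tag{14}$$

Let $\mathcal A^\Lambda=\bigcap_i\overline{\bigcup_{\varepsilon\le1/i}\mathcal A^\Lambda_\varepsilon}$. Lower semicontinuity of mass on open sets gives
$$\mu(U\setminus\mathcal A^\Lambda)\le\liminf_{\varepsilon\to0}\mu_\varepsilon(U\setminus\mathcal A_\varepsilon^\Lambda).$$
By (13), $\mu$-a.e. $x\in U$ lies in some $\mathcal A^\Lambda$. Such an $x$ is a subsequential limit of points $x_\varepsilon\in\mathcal A^\Lambda_\varepsilon$. All but countably many spheres about $x$ are $\mu$-null, so (14) and Fatou's lemma give
$$\mu(B_r(x))\ge c_\Lambda r^{d-1}\quad(0<r\le r_0),\qquad\int_0^{r_0}\frac{\sigma(B_r(x))}{\mu(B_r(x))}\frac{dr}r<\infty .$$
The second bound forces $d\sigma/d\mu=0$ a.e. Hence $\sigma=0$, which is assertion 1.

Since $\xi\to0$, identity (9) gives, for every $\eta\in C_c^1(\Omega;\mathbb R^d)$,
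$$\delta V(\eta)=\lim\int\mathsf T:D\eta=-\lim\int w\nabla u\cdot\eta\le\Big(\liminf\varepsilon^{-1}\!\int w^2\Big)^{1/2}\|\eta\|_{L^2(\mu)}. \tag{15}$$
This is assertion 3. Allard's rectifiability theorem [Si, Theorem 42.4] states that a varifold with locally bounded first variation and a.e. positive density is rectifiable. Thus $V$ is rectifiable. It is therefore determined by $\mu$, and the whole sequence converges.

### 2.4 Integrality

We begin with a one-dimensional estimate.

**Lemma 5.** *Let $y\in C^2([t_-,t_+])$, and let $e_1,\xi_1$ be its energy and discrepancy densities. Put $D=\int|\xi_1|$ and $K=\int(\varepsilon^3y''^2+\varepsilon^{-1}W'(y)^2)$. Then*
$$\operatorname{dist}\Big(\int e_1,\ \tau\mathbb Z\Big)\le C\big(D+\sqrt{DK}+W(y(t_-))+W(y(t_+))\big).$$

*Proof.* Since $0\le e_1-|G(y)'|\le|\xi_1|$, it suffices to treat $\int|G(y)'|$. Let $k=(W(y)-\varepsilon^2y'^2)_+$. Where $k>0$, we have $\varepsilon y'^2\le2|\xi_1|$ and $e_1\le3|\xi_1|$. Hence
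$$\int|k'|\le\int_{\{k>0\}}|y'|\,\big(|W'(y)|+2\varepsilon^2|y''|\big)\le C\sqrt{DK}.$$

Let $(p,q)$ be a component of $\{y'\ne0\}\cap(t_-,t_+)$. If $k>0$ throughout $(p,q)$, then $\int_p^q|G(y)'|\le3\int_p^q|\xi_1|$.

Otherwise $k(p)+k(q)\le\int_p^q|k'|$. By (5), the number $\int_p^q|G(y)'|=|G(y(q))-G(y(p))|$ lies within $C(W(y(p))+W(y(q)))$ of $\{0,\tau\}$. At an endpoint other than $t_\pm$ we have $y'=0$, so $W(y)=k$ there.

Summing over the components proves the lemma. $\square$

Pass to a subsequence with $\varepsilon^{-1}w^2dx\to\alpha$. At $\mu$-a.e. $x_0$, we have $\alpha(B_r(x_0))=O(r^{d-1})$, and the blow-ups of $V$ converge to a hyperplane with some multiplicity $\theta>0$. We must show that $\theta\in\tau\mathbb Z$.

Take this hyperplane to be $\{x_d=0\}$, and write $x=(x',x_d)$. The function $u_\varepsilon(x_0+r\,\cdot)$, with parameter $\varepsilon/r$, has the correspondingly rescaled varifold. Its Willmore energy on $B_R$ is $r^{3-d}\varepsilon^{-1}\int_{B_{Rr}(x_0)}w^2$, whose limsup in $\varepsilon$ is $O(r^2)$.

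A diagonal choice therefore gives a new sequence, again denoted $u_\varepsilon$, on a large ball. Its varifolds converge to $\theta$ times the hyperplane, and $\varepsilon^{-1}\int w^2\to0$. Locally in $L^1$ we have $\xi\to0$ by §2.3, and $\varepsilon|\nabla_{x'}u|^2\to0$ by varifold convergence.

Fix $\chi\in C_c^\infty((-3,3);[0,1])$ equal to $1$ on $[-2,2]$. On the unit ball $B'\subset\mathbb R^{d-1}$, put
$$p_\varepsilon(x')=\int\chi(x_d)\,e(x',x_d)\,dx_d .$$
Then $p_\varepsilon\to\theta$ weakly as measures. We claim that $p_\varepsilon\to\theta$ locally in measure. The argument is that of Allard's strong constancy lemma [Al]; see also [DDG].

By (9), $\nabla p_\varepsilon=\operatorname{div}\mathsf F+f$, where for $i,l<d$
$$\mathsf F_{il}=\int\chi\,\varepsilon\,\partial_iu\,\partial_lu\,dx_d,\qquad f_i=\int\big(\chi\,w\,\partial_iu-\chi'\varepsilon\,\partial_iu\,\partial_du\big)dx_d .$$
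Both tend to $0$ in $L^1(B')$. Let $\mathsf K\in L^1_{\rm loc}$ be the gradient of the fundamental solution of the Laplacian on $\mathbb R^{d-1}$. For $\phi\in C_c^\infty(B')$,
$$\phi p_\varepsilon=\mathsf K*\nabla(\phi p_\varepsilon)=\mathsf K*\operatorname{div}(\phi\mathsf F)+\mathsf K*(\phi f-\mathsf F\nabla\phi+p_\varepsilon\nabla\phi).$$
The first term tends to $0$ in measure, by the Calderón–Zygmund weak $(1,1)$ inequality. (For $d=2$ it is simply $\phi\mathsf F$.) The last bracket has fixed compact support, is bounded in $L^1$, and converges weakly as measures to $\theta\nabla\phi$. Approximating $\mathsf K$ in $L^1_{\rm loc}$ by continuous kernels shows that the second term tends to $\mathsf K*(\theta\nabla\phi)=\theta\phi$ in $L^1_{\rm loc}$. This proves the claim.

By the claim, (11) and Chebyshev's inequality, we can choose $x'_\varepsilon$ with $p_\varepsilon(x'_\varepsilon)\to\theta$ such that, along the vertical line through $x'_\varepsilon$,
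$$\int_{-3}^3\big(|\xi|+\varepsilon|\nabla_{x'}u|^2\big)+\int_{1\le|x_d|\le3}e\to0,\qquad\int_{-3}^3\big(\varepsilon^3|D^2u|^2+\varepsilon^{-1}W'(u)^2\big)\le C .$$
Choose $t_\pm$ with $\pm t_\pm\in[1,2]$ and $W(u(x'_\varepsilon,t_\pm))\to0$. Apply Lemma 5 to $y=u(x_\varepsilon',\cdot)$. Here $\int e_1\to\theta$, $D\to0$ and $K\le C$, so $\theta\in\tau\mathbb Z$. Theorem 2 is proved. $\square$

## 3. Paths of bounded action

This section follows [MR] and [BBP], with Theorem 2 in place of [RS].

For $v\in\mathcal P_\varepsilon$ and $\psi\in C^1(Q)$, the chain rule gives
$$\frac d{dt}\int\psi e=\int\big(e\,\partial_t\psi+\psi w\dot v-\varepsilon\dot v\,\nabla v\cdot\nabla\psi\big),\qquad\dot v=\partial_tv. \tag{16}$$
Taking $\psi=1$ and using $w\dot v\le\frac\varepsilon4(\dot v+w/\varepsilon)^2$, we get
$$\sup_tF_\varepsilon(v_t)\le F_\varepsilon(\bar u^\varepsilon)+S_\varepsilon(v),\qquad\int_Q(\varepsilon\dot v^2+\varepsilon^{-1}w^2)\le2F_\varepsilon(\bar u^\varepsilon)+4S_\varepsilon(v). \tag{17}$$
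Expanding $\|w\|^2$ as in Lemma 4 also gives
$$\|W'(v)\|_Q^2\le\varepsilon^2\|w\|_Q^2+2L\varepsilon^2\|\nabla v\|_Q^2. \tag{18}$$

**Proposition 6.** *Let $v^\varepsilon\in\mathcal P_\varepsilon$ have bounded action. Along a subsequence:*

1. *$\pi_\varepsilon v^\varepsilon\to(u,V)$ in $\mathcal X$, and $\xi\to0$ in $L^1(Q)$.*
2. *For every $t$, the energy measures converge to a measure $\mu_t$, with $|u_t|=1$ and $\frac\tau2|\nabla u_t|\le\mu_t$. Moreover $\mu_t=|V_t|$ for a.e. $t$.*
3. *$I(u,V)\le\liminf S_\varepsilon(v^\varepsilon)$.*

*Proof.* **Compactness.** By (5) and (17), $G(v_t^\varepsilon)$ is bounded in $W^{1,1}$, and
$$\|v^\varepsilon_t-v^\varepsilon_s\|^2\le C\|G(v^\varepsilon_t)-G(v^\varepsilon_s)\|_{L^1}\le C|t-s|^{1/2}.$$
By Arzelà–Ascoli and (5), a subsequence converges in $C([0,T];L^2)$ to some $u$ with $|u_t|=1$.

By (16) and (17), the function $t\mapsto\int\phi e$ has $BV$ norm at most $C\|\phi\|_{C^1}$. Helly's theorem gives a subsequence along which the energy measures converge for every $t$. The bound $\frac\tau2|\nabla u_t|\le\mu_t$ follows from $|\nabla G(v)|\le e$. These estimates also imply the three bounds required for admissibility.

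**The varifolds.** By Fatou's lemma, $\liminf\mathcal W_\varepsilon(v^\varepsilon_t)<\infty$ for a.e. $t$. For such $t$, Theorem 2 shows that $\tau^{-1}\mu_t$ is integral. Let $V_t$ be the varifold of $\mu_t$. It is measurable in $t$, being the limit of $V_\varepsilon^{v_t^\varepsilon}$ along a measurably chosen subsequence.

For each $N$, each continuous $f$ and a.e. $t$, Theorem 2 gives
$$\mathbf 1_{\{\mathcal W_\varepsilon(v_t^\varepsilon)\le N\}}\big(\|\xi_t\|_{L^1}+|V_\varepsilon^{v_t^\varepsilon}(f)-V_t(f)|\big)\to0 .$$
The bracket is uniformly bounded, and $|\{t:\mathcal W_\varepsilon(v^\varepsilon_t)>N\}|\le C/N$. So the bracket tends to $0$ in $L^1(0,T)$. This proves assertions 1 and 2.

**Lower semicontinuity.** Let $n$ be a unit normal to $V_t$. By (8),
$$\int_Q\varepsilon(\nabla v^\varepsilon\cdot\eta)^2\to\int(n\cdot\eta)^2d\mu$$
for continuous $\eta$. Cauchy–Schwarz and the Riesz theorem then give the following fact. If $f_\varepsilon$ is bounded in $L^2(Q)$, then along a subsequence $f_\varepsilon\sqrt\varepsilon\,\nabla v^\varepsilon\,dx\,dt\to\mathbf f\mu$, where $\mathbf f\in L^2(\mu)$ is normal and
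$$\int\psi|\mathbf f|^2d\mu\le\liminf\int_Q\psi f_\varepsilon^2\qquad\text{for all continuous }\psi\ge0. \tag{19}$$

Apply this to $a_\varepsilon=-\sqrt\varepsilon\,\dot v^\varepsilon$ and $b_\varepsilon=w/\sqrt\varepsilon$, and call the limits $\nu$ and $H$. As in (15), $H$ is the mean curvature of $V$. For $\psi\in C_c^1([0,T)\times\mathbb T^d)$, identity (16) gives
$$\int_Q\psi w\dot v^\varepsilon\to-\bar\mu(\psi_0)-\int(\partial_t\psi+\nu\cdot\nabla\psi)\,d\mu. \tag{20}$$
The left side is bounded by $C\|\psi\|_\infty$, so $\nu$ is a velocity. Finally, for $0\le\psi\le1$,
$$S_\varepsilon(v^\varepsilon)=\frac14\int_Q\big[(1-\psi)(a_\varepsilon-b_\varepsilon)^2+\psi(a_\varepsilon+b_\varepsilon)^2\big]+\int_Q\psi w\dot v^\varepsilon .$$
By (19) and (20), the liminf of this is at least the expression in braces in (2). This proves assertion 3. $\square$

It follows that $\underline S\ge I$.

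It also follows that $\{\underline S\le\ell\}$ is compact. Given points $z_i$ in this set, choose $\varepsilon_i\to0$ and $v^i$ with $S_{\varepsilon_i}(v^i)\le\ell+1/i$ and $\mathsf d(\pi_{\varepsilon_i}v^i,z_i)\le1/i$. By Proposition 6, a subsequence of $(z_i)$ converges for $\mathsf d$ to a point of the same set. By (17) the set has bounded mass, so $\mathsf d$ induces its topology.

## 4. Removing the noise

### 4.1 The linear equation

Let $\mathcal B$ be the separable Banach space of $X\in C(Q)\cap C([0,T];H^1)$ with $X_0=0$, with norm
$$|X|_\varepsilon=\varepsilon^{-1}\|X\|_\infty+\sup_t\|\nabla X_t\|.$$
Let $X^\varepsilon$ solve $dX=(\Delta-\varepsilon^{-2})X\,dt+\sqrt{2\lambda_\varepsilon}\,j_\varepsilon*dB$ with $X_0=0$.

**Lemma 7.** *Almost surely $X^\varepsilon\in\mathcal B$, and $\mathbb E|X^\varepsilon|_\varepsilon\le C\sqrt{\rho_\varepsilon}$.*

*Proof.* We use a standard consequence of Dudley's entropy bound [Le]. Suppose a centred Gaussian field on $Q$ has variance at most $\delta^2\le1$ and increments of variance at most $C(|t-s|+|x-y|^2)$. Then it has a continuous version, whose squared supremum has mean at most $C\delta^2\log(2+\delta^{-1})$.

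Put $\omega_k=4\pi^2|k|^2+\varepsilon^{-2}$ and $c_k=\lambda_\varepsilon|\hat j_\varepsilon(k)|^2$. The Fourier modes of $X^\varepsilon$ are Ornstein–Uhlenbeck processes with
$$\mathbb E|\hat X_t(k)|^2\le c_k/\omega_k,\qquad\mathbb E|\hat X_t(k)-\hat X_s(k)|^2\le3c_k|t-s| .$$
Apply the bound to $X^\varepsilon/(\sum c_k)^{1/2}$ with $\delta=\varepsilon$. This gives $\mathbb E\|X^\varepsilon\|_\infty^2\le C\varepsilon^2\rho_\varepsilon$.

Apply it to each normalized mode with $\delta=\omega_k^{-1/2}$. This gives $\sum_k\omega_k\,\mathbb E\sup_t|\hat X_t(k)|^2\le C\rho_\varepsilon$, which yields both continuity in $H^1$ and the gradient bound. $\square$

### 4.2 The solution map

We split off the linear part, as in [DD]. For $X\in\mathcal B$ and $g\in L^2(Q)$, set $\Phi(X,g)=X+a$, where $a\in\mathcal P_\varepsilon$ solves
$$\partial_ta=\Delta a-\varepsilon^{-2}W'(a+X)+\varepsilon^{-2}X+g. \tag{21}$$
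This problem is well posed. It remains so if we add a term $\mathcal L_ta$, with $\mathcal L_t:H^1\to L^2$ bounded, linear and continuous in $t$.

To see this, fix $\varepsilon$ and let $T_k$ denote truncation at $\pm k$. Replace $W'(a+X)$ by $W'(a)+[W'(T_ka+X)-W'(T_ka)]$. The equation becomes the gradient flow of the semiconvex functional $\varepsilon^{-1}F_\varepsilon$, perturbed by a Lipschitz map $H^1\to L^2$. The forced gradient flow has a unique solution in $\mathcal P_\varepsilon$ for each forcing in $L^2(Q)$ [Br, Theorem 3.6], so a contraction argument solves the perturbed equation.

By (7), the bracket is bounded by $C(1+\sqrt{W(a)})$ uniformly in $k$. The energy identity, Gronwall's lemma and (18) therefore bound $a$ in $\mathcal E$ and $W'(a)$ in $L^2(Q)$. We can then let $k\to\infty$ by compactness.

Test the difference of two equations with the difference of their solutions, and use $W''\ge-L$ and (7). This gives uniqueness. It also shows that $a\in C([0,T];L^2)\cap L^2(0,T;H^1)$ depends continuously and non-anticipatively on $(X,g)$.

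The solution of (1) is $u^\varepsilon=\Phi(X^\varepsilon,0)$. It is the only solution with $W'(u)\in L^2(Q)$, so it agrees with that of [BBP] when $d\le3$. The variable $\pi_\varepsilon u^\varepsilon$ is Borel, because its pairings with test functions are measurable and $\mathbf V$ is a countable union of weak* compact metrizable sets.

For $h\in L^2(Q)$, let $X^h$ solve $\partial_tX^h=(\Delta-\varepsilon^{-2})X^h+\sqrt{2\lambda_\varepsilon}\,j_\varepsilon*h$ with $X_0^h=0$. Then
$$\Phi(X+X^h,0)=\Phi\big(X,\sqrt{2\lambda_\varepsilon}\,j_\varepsilon*h\big),\qquad S_\varepsilon(\Phi(0,g))=\tfrac\varepsilon4\|g\|_Q^2. \tag{22}$$

### 4.3 A nonlinear corrector

Subtracting $X$ from the solution leaves an error throughout the bulk. We subtract instead a corrector whose error vanishes wherever the solution is close to $\pm1$. Put
$$\Theta(p,q)=\int_0^1W''(p+s(q-p))\,ds,\qquad M=\max(m,\Theta).$$
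Both functions are symmetric in $(p,q)$.

**Lemma 8.** *Let $X\in\mathcal B$ and $\varsigma\in\{\pm1\}$, and let $p:Q\to\mathbb R$ satisfy $\sup_t\int W(p_t)<\infty$. There is a unique bounded $Y$ such that $Z=Y-X\in\mathcal E$, $Z_0=0$, and*
$$\partial_tZ=\Delta Z-\varepsilon^{-2}M(p,q)Y+\varepsilon^{-2}X,\qquad q:=p+\varsigma Y. \tag{23}$$
*For fixed $p$, the path $Y\in C([0,T];L^2)$ depends continuously and non-anticipatively on $X$.*

*Put $r=\varepsilon^{-2}(M-\Theta)(p,q)\,Y$. There is $\kappa_0>0$, independent of $\varepsilon$, such that $|X|_\varepsilon\le\kappa\le\kappa_0$ implies*
$$\|Y\|_\infty\le C\kappa\varepsilon,\qquad\sup_t\|\nabla Y_t\|^2\le C\kappa^2\Big(1+\sup_t\!\int W(p_t)\Big),\qquad\varepsilon r^2\le\frac{C\kappa^2}\varepsilon\min\{W(p),W(q)\}. \tag{24}$$

*Proof.* Let $N(y)=M(p,p+\varsigma y)\,y$. For $y\ge0$ this is the maximum of $my$ and $\varsigma(W'(p+\varsigma y)-W'(p))$, and for $y\le0$ it is their minimum. Hence $N'\ge-L$. By (7), $|N'|\le C_R(1+\sqrt{W(p)})$ on $[-R,R]$. Uniqueness and the dependence on $X$ follow by the $L^2$ estimate used for (21).

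For existence, let $R_1=(1+1/m)\|X\|_\infty$ and $R=R_1+\|X\|_\infty$. Replace $N(Y)$ by $N(T_RY)$, which is dominated by a fixed function in $L^2(Q)$. Schauder's fixed point theorem gives a solution.

Where $Z>R_1$, we have $T_RY\ge\|X\|_\infty/m$, and so $N(T_RY)\ge X$. Testing with $(Z-R_1)_+$ gives $Z\le R_1$. Similarly $Z\ge-R_1$. Thus $|Y|\le R$, the truncation is inactive, and the first bound in (24) holds.

Rewrite (23) as $\partial_tZ=(\Delta-\varepsilon^{-2})Z+\varepsilon^{-2}(1-M)Y$. Duhamel's formula gives
$$\|\nabla Z_t\|\le\varepsilon^{-2}\int_0^\infty s^{-1/2}e^{-s/\varepsilon^2}ds\;\sup_t\|(1-M)Y\|\le C\varepsilon^{-1}\|Y\|_\infty\sup_t\|1-M\| .$$
With (7), this is the second bound.

Finally, $0\le M-\Theta\le m+L$. Choose $\kappa_0$ so that $|Y|\le r_*$. Then $M=\Theta$ whenever $[p]\le r_*$ or $[q]\le r_*$. Elsewhere $W(p),W(q)\ge c>0$, which gives the third bound. $\square$

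We use the lemma with $u=v+Y$, taking either $(p,\varsigma)=(u,-1)$ or $(p,\varsigma)=(v,1)$. Since $W'(u)-W'(v)=\Theta(u,v)Y$, comparing (21) with (23) gives
$$u=\Phi(X,g)\iff v=\Phi(0,g+r). \tag{25}$$

**Proposition 9.** *After decreasing $\kappa_0$ if necessary, the following holds. If $|X|_\varepsilon\le\kappa\le\kappa_0$, $\frac\varepsilon4\|g\|_Q^2\le\ell$ and $u=\Phi(X,g)$, then there is $v\in\mathcal P_\varepsilon$ with*
$$S_\varepsilon(v)\le\ell+C_\ell\kappa,\qquad|u-v|_\varepsilon\le C_\ell\kappa .$$
*Moreover, $\sup_tF_\varepsilon(u_t)+\|W'(u)\|_Q\le C_\ell$.*

*Proof.* Take $(p,\varsigma)=(u,-1)$ and $v=u-Y$. By (25), (24) and (17),
$$\sqrt{S_\varepsilon(v)}\le\sqrt\ell+\tfrac12\sqrt\varepsilon\,\|r\|_Q\le\sqrt\ell+C\kappa\sqrt{1+S_\varepsilon(v)} .$$
For small $\kappa_0$, this gives the bound on $S_\varepsilon(v)$. The other bounds follow from (17), (18), (24) and (7). $\square$

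**Lemma 10.** *Let $v^\varepsilon$ have bounded action, with $\pi_\varepsilon v^\varepsilon\to z$. Let $\tilde u^\varepsilon=v^\varepsilon+y^\varepsilon\in C([0,T];H^1)$ satisfy $\sup_tF_\varepsilon(\tilde u_t^\varepsilon)+\|W'(\tilde u^\varepsilon)\|_Q\le C$ and*
$$\sup_t\|y_t^\varepsilon\|+\varepsilon^{-1}\|y^\varepsilon\|_Q+\|\nabla y^\varepsilon\|_Q\to0 .$$
*Then $\pi_\varepsilon\tilde u^\varepsilon\to z$ in $\mathcal X$.*

*Proof.* By (6) and (18), $\varepsilon^{-1}(W(\tilde u^\varepsilon)-W(v^\varepsilon))\to0$ in $L^1(Q)$. The difference of the gradient energy densities also tends to $0$ in $L^1(Q)$. By Proposition 6, the discrepancies of both sequences therefore vanish in $L^1(Q)$. Now (8) shows that the two varifold paths have the same limit on smooth test functions. Their masses are uniformly bounded, so the convergence holds in $\mathcal X$. $\square$

## 5. Proof of Theorem 1

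Put $\kappa_\varepsilon=4\,\mathbb E|X^\varepsilon|_\varepsilon$ and $\mathcal G_\varepsilon=\{X\in\mathcal B:|X|_\varepsilon\le\kappa_\varepsilon\}$. Then $\mathbb P(X^\varepsilon\in\mathcal G_\varepsilon)\ge3/4$, and $\kappa_\varepsilon\to0$ by Lemma 7.

### 5.1 The upper bound

The properties of $\underline S$ were proved in §3. For the probability estimate we use the isoperimetric approach to Gaussian large deviations [Le].

Borell's inequality [Bo] implies the following. If a closed set $\mathcal G$ has centred Gaussian measure at least $1/2$, and $\mathcal K$ is the Cameron–Martin unit ball, then the complement of $\mathcal G+R\mathcal K$ has measure at most $e^{-R^2/2}$. For the law of $X^\varepsilon$, this ball is $\mathcal K=\{X^h:\|h\|_Q\le1\}$.

Let $0<\ell<\inf_{\mathcal C}\underline S$ and $R^2=2\ell/(\varepsilon\lambda_\varepsilon)$. By (22) and $|\hat j_\varepsilon|\le1$, with probability at least $1-e^{-\ell/(\varepsilon\lambda_\varepsilon)}$ the solution $u^\varepsilon$ lies in
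$$\mathcal U_\varepsilon=\{\Phi(X,g):X\in\mathcal G_\varepsilon,\ \tfrac\varepsilon4\|g\|_Q^2\le\ell\}.$$
It therefore suffices to show that $\pi_\varepsilon(\mathcal U_\varepsilon)\cap\mathcal C=\emptyset$ for small $\varepsilon$.

Suppose instead that, along a subsequence, there are $\tilde u^\varepsilon\in\mathcal U_\varepsilon$ with $\pi_\varepsilon\tilde u^\varepsilon\in\mathcal C$. Let $v^\varepsilon$ be the paths given by Proposition 9. By Proposition 6, a further subsequence has $\pi_\varepsilon v^\varepsilon\to z$, and then $\underline S(z)\le\ell$. By Lemma 10, $\pi_\varepsilon\tilde u^\varepsilon\to z$, so $z\in\mathcal C$. This contradicts the choice of $\ell$ and proves (a).

### 5.2 The lower bound

Let $z\in\mathcal O$ with $s=\overline S(z)<\infty$. Choose $v^\varepsilon=\Phi(0,g^\varepsilon)$ with $\pi_\varepsilon v^\varepsilon\to z$ and $\limsup\frac\varepsilon4\|g^\varepsilon\|_Q^2\le s$.

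Given $X\in\mathcal B$, apply Lemma 8 with $(p,\varsigma)=(v^\varepsilon,1)$. Put $\tilde u=v^\varepsilon+Y$ and $\tilde g=g^\varepsilon-r$. By (25), $\tilde u=\Phi(X,\tilde g)$. By (24), $\frac\varepsilon4\|\tilde g\|_Q^2\le s+o(1)$ uniformly for $X\in\mathcal G_\varepsilon$.

The noise can only produce forces of the form $j_\varepsilon*f$, so we add a feedback term. Let $u^*$ solve
$$u^*=\Phi(X,j_\varepsilon*f),\qquad f=\tilde g-(L+1)\varepsilon^{-2}(u^*-\tilde u).$$
This is well posed by §4.2, and $f$ is a measurable, non-anticipative function of $X$. The difference $y=u^*-\tilde u$ vanishes at $t=0$ and solves
$$\partial_ty=\Delta y-\varepsilon^{-2}\big(W'(u^*)-W'(\tilde u)+(L+1)y\big)+(j_\varepsilon*f-f).$$
By the hypothesis of (b), $|\langle j_\varepsilon*f-f,y\rangle|\le\gamma_\varepsilon\|f\|\,\|\nabla y\|$. Testing with $y$ therefore gives
$$\|y_t\|^2+\int_0^t\big(\|\nabla y\|^2+2\varepsilon^{-2}\|y\|^2\big)\le\gamma_\varepsilon^2\|f\|_Q^2. \tag{26}$$
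In particular, $\|f-\tilde g\|_Q\le(L+1)(\gamma_\varepsilon/\varepsilon)\|f\|_Q$.

Hence, uniformly on $\mathcal G_\varepsilon$, we have $\frac\varepsilon4\|f\|_Q^2\le s+o(1)$, and the right side of (26) is $O(\gamma_\varepsilon^2/\varepsilon)=o(1)$. Proposition 9 bounds $\sup_tF_\varepsilon(u_t^*)+\|W'(u^*)\|_Q$.

By (24), (26) and Lemma 10, $\pi_\varepsilon u^*\to z$ for every choice of points $X\in\mathcal G_\varepsilon$. Thus, for small $\varepsilon$, we have $\pi_\varepsilon u^*\in\mathcal O$ for all $X\in\mathcal G_\varepsilon$.

Fix $\delta>0$ and put $R^2=2(s+\delta)/(\varepsilon\lambda_\varepsilon)$. Let $h=f(X^\varepsilon)/\sqrt{2\lambda_\varepsilon}$, switched off once $\int_0^t\|h\|^2$ reaches $R^2$. For small $\varepsilon$, it is never switched off on the event $\{X^\varepsilon\in\mathcal G_\varepsilon\}$.

The stochastic integral $\mathcal N=\int_0^T\langle h,dB\rangle$ has $\mathbb E\mathcal N^2\le R^2$, so $\mathbb P(\mathcal N>2R)\le1/4$. By Girsanov's theorem and (22),
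$$\mathbb P(\pi_\varepsilon u^\varepsilon\in\mathcal O)=\mathbb E\Big[\mathbf 1_{\{\pi_\varepsilon\Phi(X^\varepsilon+X^h,0)\in\mathcal O\}}\,e^{-\mathcal N-\|h\|_Q^2/2}\Big]\ge\tfrac12e^{-2R-R^2/2}.$$
By (4), $\varepsilon\lambda_\varepsilon\to0$. So the liminf in (b) is at least $-(s+\delta)$, which proves the lower bound.

On a separable metric space, every sequence of functionals has a $\Gamma$-convergent subsequence [DM, Theorem 8.5]. Along such a subsequence $\underline S=\overline S$, and the two bounds give the full principle. This proves (b).

### 5.3 Smooth evolutions

The initial data need not have the form of a one-dimensional profile. We therefore construct a recovery sequence by solving an equation with a drift. We identify its limit using the squared distance as a test function, as in [AS].

Let $\sigma\in C^\infty(Q)$ equal the signed distance to $\Sigma_t$ near $\Sigma_t$ and vanish only on $\Sigma_t$. Put $b=(\Delta\sigma-\partial_t\sigma)\nabla\sigma$. On $\Sigma_t$ we have $\nu=-\partial_t\sigma\,\nabla\sigma$ and $H_\Sigma=-\Delta\sigma\,\nabla\sigma$, so $b=\nu-H_\Sigma$ there. Let $v^\varepsilon\in\mathcal P_\varepsilon$ solve
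$$\partial_tv+b\cdot\nabla v=\Delta v-\varepsilon^{-2}W'(v).$$
By (16), $\frac d{dt}F_\varepsilon\le CF_\varepsilon$. Hence $S_\varepsilon(v^\varepsilon)=\frac14\int_Q\varepsilon(b\cdot\nabla v^\varepsilon)^2$ is bounded.

Consider any subsequential limit given by Proposition 6, with phase $u$, measures $\mu_t$, unit normal $n$ and mean curvature $H$. By (16) and (19), for smooth $\psi\ge0$,
$$\mu_t(\psi_t)\le\bar\mu(\psi_0)+\int_0^t\!\!\int\Big[\partial_t\psi+H\cdot\nabla\psi+(b\cdot n)(n\cdot\nabla\psi)-\psi(|H|^2+b\cdot H)\Big]d\mu_s\,ds. \tag{27}$$

**The support.** Take $\psi=\sigma^2/2$. The last term in the bracket is at most $|b|^2\psi/4$. By the definition of $H$, we may replace $H\cdot\nabla\psi$ by $-\Delta\psi+n\cdot D^2\psi\,n$.

Put $q^2=1-(n\cdot\nabla\sigma)^2$. Near $\Sigma_t$, where $D^2\sigma\,\nabla\sigma=0$, the first three terms then add up to
$$-q^2+\sigma\big[n\cdot D^2\sigma\,n-(\Delta\sigma-\partial_t\sigma)q^2\big]\le-q^2(1-C|\sigma|)\le0 .$$
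Away from $\Sigma_t$ they are at most $C\psi$. Since $\bar\mu(\psi_0)=0$, Gronwall's lemma shows that $\mu_t$ is supported on $\Sigma_t$.

Thus $u_t$ is locally constant off $\Sigma_t$, and continuity in $L^1$ forces $u=\chi$. Consequently $\mu_t\ge\mu_t^\Sigma:=\tau\mathcal H^{d-1}|_{\Sigma_t}$.

**The multiplicity.** For a.e. $t$, the measure $\mu_t$ is rectifiable and carried by $\Sigma_t$, so $n=\pm\nabla\sigma$. Testing the first variation with fields $\phi\nabla\sigma$ gives $H\cdot\nabla\sigma=-\Delta\sigma$. Hence
$$|H|^2+b\cdot H\ge|H_\Sigma|^2+b\cdot H_\Sigma=\nu\cdot H_\Sigma .$$
Take $\psi=1$ in (27) and compare with the identity $\frac d{dt}\mu_t^\Sigma(\mathbb T^d)=-\int\nu\cdot H_\Sigma\,d\mu_t^\Sigma$. This gives
$$0\le(\mu_t-\mu_t^\Sigma)(\mathbb T^d)\le C\int_0^t(\mu_s-\mu_s^\Sigma)(\mathbb T^d)\,ds .$$
So $\mu_t=\mu_t^\Sigma$. The whole sequence $\pi_\varepsilon v^\varepsilon$ therefore converges to $z$, and
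$$\overline S(z)\le\lim S_\varepsilon(v^\varepsilon)=\frac\tau4\int_0^T\!\!\int_{\Sigma_t}|\nu-H_\Sigma|^2\,d\mathcal H^{d-1}dt. \tag{28}$$

**The velocity.** Let $\nu'$ be any velocity of $V$. Since $\nu$ is also a velocity, $|\int(\nu'-\nu)\cdot\nabla\psi\,d\mu|\le C\|\psi\|_\infty$. Take $\psi=\eta\,\phi\sin(\sigma/\eta)$ with $\phi\in C_c^1((0,T)\times\mathbb T^d)$, and let $\eta\downarrow0$. We obtain $(\nu'-\nu)\cdot\nabla\sigma=0$, so $\nu'=\nu$.

Choosing $\psi=0$ in (2) now shows that $I(z)$ is at least the right side of (28). Since $I\le\underline S\le\overline S$, this proves (c). $\square$
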